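\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Specialization of higher Chow cycles and Runge's method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
Independent classes in $K_2$ of a family of curves can become dependent on a special fiber. Bloch and Grayson \cite{BG} met this phenomenon numerically, as ``exotic relations'' for the elliptic dilogarithm. There are infinitely many linear combinations which might vanish, so the special fibers could a priori be Zariski dense. We prove that they are not dense, provided that the regulators of the classes are independent on one fiber. The base may have any dimension, and no assumption is made on the monodromy.

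\vskip 3mm
Let $f:\mathcal X\to B$ be a smooth projective morphism of relative dimension $d$, where $B$ is a smooth connected quasi-projective complex variety. A higher Chow cycle $\xi\in CH^n(\mathcal X,m)_\Q$, $m\geq 1$, has a Beilinson regulator on every fiber $X_t$. It also has a topological invariant
$$
[\xi]\in H^1(B,V),\qquad V:=R^{2n-m-1}f_*\Q(n),
$$
the first Leray component of its Betti class.

\begin{theorem}\label{main}
Suppose that $m\geq2$, and that $n\leq m$ or $n>d$. Let $\Gamma\subset CH^n(\mathcal X,m)_\Q$ be a finite dimensional subspace. Then there is a dense Zariski open subset $B^\circ\subset B$ with the following property. If $\xi\in\Gamma$ restricts to zero on $X_t$ for some $t\in B^\circ(\C)$, then $[\xi]=0$, and the regulator of $\xi$ vanishes on every fiber.
\end{theorem}

The condition on $n$ includes the Milnor case $n=m$. It holds for all $n$ if $d\leq2$. Since $K_m(\mathcal X)_\Q=\oplus_n CH^n(\mathcal X,m)_\Q$, this gives

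\begin{corollary}\label{cor1}
Suppose that the fibers are curves or surfaces, and $m\geq2$. Let $\xi_1,\ldots,\xi_r\in K_m(\mathcal X)_\Q$ have $\Q$-linearly independent regulators on one fiber. Then they are linearly independent in $K_m(X_t)_\Q$ for every $t$ outside a proper Zariski closed subset of $B$.
\end{corollary}

Both statements are false for $m<2$. The units $t$ and $1-t$ are multiplicatively dependent for infinitely many $t$, and a section of a non-isotrivial elliptic surface is torsion on infinitely many fibers.

\subsection{Specialization theorems and the Zilber--Pink conjecture}
For points of abelian varieties and for units, the exceptional parameters on a curve have bounded height, by Silverman \cite{Si} and Bombieri--Masser--Zannier \cite{BMZ}. Habegger \cite{Ha} proved a height bound for subvarieties of tori of any dimension. For $K_2$ of curves, independence has been proved for large values of a parameter by estimating regulators, see \cite{DJZ}. The open image theorem of Cadoret and Tamagawa \cite{CT} controls the points of {\it bounded degree} on a {\it one dimensional} base.

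The vanishing of a cycle $\xi$ as in Theorem \ref{main}, with $[\xi]\neq0$, is an atypical condition: its codimension is at most half of the expected one, see Section 5.2. So Theorem \ref{main} is predicted by the Zilber--Pink conjecture for variations of mixed Hodge structure, stated by Klingler \cite{Kl}. The zero locus of one admissible normal function is algebraic \cite{BP}, and atypical loci of positive dimension are studied in \cite{BKU}, \cite{KT}. The difficulty which remains is to control isolated points, of arbitrary degree, for all $\xi\in\Gamma$ at once. As far as we know, Theorem \ref{main} was open already for $K_2$ of curves.

We do not prove Klingler's conjecture itself. It is about Hodge classes alone, whereas we use the vanishing of the Hodge and $\ell$-adic regulators together.

\subsection{Exotic relations}
Let $P$ be a point of order $N$ on an elliptic curve $E$. Beilinson \cite{Be} defined the Eisenstein symbols ${\rm Eis}^k(aP)\in CH^{k+1}(E^k,k+1)_\Q$. For $k=1$ their regulators are the values of the elliptic dilogarithm which were computed in \cite{BG}.

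\begin{corollary}\label{cor2}
Fix $N\geq5$ and $k\geq1$. Up to isomorphism, there are only finitely many pairs $(E,P)$ over $\C$ for which the symbols ${\rm Eis}^k(aP)$, $0<a<N/2$, are linearly dependent.
\end{corollary}

\subsection{The scheme of the proof}
We fix a {\it real} direction $\xi_0\in\Gamma_\R$ and treat all relations whose direction is close to $\xi_0$. By compactness this is enough.

{\it Residues}. If $\xi$ vanishes at $t$, then at each place of the field of definition of $t$ the point $t$ can approach the boundary of $B$ only in those directions where the residue of $\xi$ is small (Section 3).

{\it Auxiliary functions}. A root of a weighted Hodge norm of the regulator is plurisubharmonic, and has logarithmic growth. From it we get regular functions on $B$ which tend to zero in all those directions (Section 4). The exponent of the root is the one in Kato's heights of mixed motives \cite{Ka}.

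{\it Runge's method}. At an exceptional point the values of these functions have bounded denominators, and all their conjugates lie in a set of small capacity. There are finitely many such numbers. Degenerate directions $\xi_0$ are removed by induction, using the Ax--Schanuel theorem (Section 5).

\section{Extension data}

\subsection{Definitions}
From now on $m\geq2$ is fixed. Except in Section 5.4, $B$ denotes a smooth connected quasi-projective scheme over $\Q$, of dimension $b$. The manifold $B(\C)$ may have several conjugate components.

\begin{definition}\label{datum}
An extension datum on $B$ is a finite dimensional $\Q$-vector space $\Gamma$ with the structures {\rm (H)} and {\rm (L)}, subject to the condition {\rm (F)}:

{\rm (H)} An extension $0\to V\to E\to\Gamma\to0$ of admissible graded-polarizable variations of mixed $\Q$-Hodge structure on $B(\C)$, admitting lattices. Here $\Gamma$ is constant of type $(0,0)$, and $V$ is pure, with Hodge types among $(-1,-m),(-2,1-m),\ldots,(-m,-1)$.

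{\rm (L)} For $\ell=2,3$, an extension $0\to V_\ell\to E_\ell\to\Gamma\otimes\Q_\ell\to0$ of lisse sheaves on a model of $B$ of finite type over $\Z$. On $B(\C)$ it is identified with the extension of local systems {\rm (H)}$\,\otimes\,\Q_\ell$.

{\rm (F)} For a closed point $t\in B$ and a finite place $v\nmid\ell$ of $\Q(t)$, no eigenvalue on $V_{\ell,t}$ of a Frobenius lift at $v$ is a root of unity.
\end{definition}

An element $\xi\in\Gamma_\R$ has a class $[\xi]\in H^1(B(\C),V_\R)$. Put $\Gamma_0:=\{\xi\in\Gamma:[\xi]=0\}$. By (L), it suffices to test this condition on one component of $B(\C)$.

For a closed point $t$, let $K_t\subset\Gamma$ be the subspace of those $\xi$ which lift to a real vector of $F^0E$ at every complex point above $t$, and to a Galois invariant vector of $E_{\ell,t}$ for $\ell=2,3$. We call it the {\it space of relations} at $t$. Here is the statement we shall prove.

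\begin{theorem}\label{abstract}
For every extension datum there is a dense open subset $B^\circ\subset B$ such that $K_t\subset\Gamma_0$ for all closed points $t\in B^\circ$.
\end{theorem}

A datum can be restricted to a subspace of $\Gamma$. It can be divided by a subobject of $V$, meaning a subvariation together with matching subsheaves; this can only enlarge $K_t$. It can also be pulled back by a morphism $g:B'\to B$, and then $K_{t'}=K_{g(t')}$. If $g$ is dominant, the image of the fundamental group has finite index, so $\Gamma_0$ does not change. In this case Theorem \ref{abstract} for $B'$ implies it for $B$.

\subsection{The datum attached to higher Chow cycles}
Let $f$ and $\Gamma$ be as in Theorem \ref{main}, but over the $\Q$-scheme $B$. Put $i=2n-m-1$. We use the cycle class maps with values in mixed Hodge modules \cite{Sa}, and in continuous \'etale cohomology of a model \cite{Ja}. The sheaf $R^{i+1}f_*\Q(n)$ has weight $-m\neq0$. Hence the Leray spectral sequence turns these classes into extensions of $\Gamma$ by $V=R^if_*\Q(n)$ and by its $\ell$-adic versions. This gives (H) and (L), compatibly with restriction to fibers.

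The hypothesis on $n$ says that $n>\min(i,d)$. So $V$ has weight $-m-1$ and $F^0V=0$, which gives the required Hodge types. At any finite place $v\nmid\ell$, the Frobenius weights on $H^i$ of a smooth projective variety of dimension $d$ are at most $2\min(i,d)$. This follows from the weight spectral sequence \cite{RZ} and alterations \cite{dJ}. Therefore (F) holds.

If a cycle $\xi\in\Gamma$ restricts to zero on $X_t$, then clearly $\xi\in K_t$.

\subsection{The real regulator}
Since $F^0V=0$, every $\xi\in\Gamma_\R$ has a unique lift $\nu_\xi$ to $F^0E$. It is a holomorphic section. Set
$$
r_\xi:={\rm Im}\,\nu_\xi\in V_\R,\qquad \omega_\xi:=\nabla\nu_\xi\in\Omega^1_B\otimes F^{-1}V,\qquad Z_\xi:=\{r_\xi=0\}\subset B(\C).
$$
For cycles, $r_\xi(t)$ is the Beilinson regulator on $X_t$. If $\xi\in K_t$, all complex points above $t$ lie in $Z_\xi$. The weight of $V$ is at most $-3$, whence
\begin{equation}\label{gap}
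F^{-1}V\cap\overline{F^{-1}V}=0.
\end{equation}

We shall freely use Deligne's theorem that the local system $V$ is semisimple, and the theorem of the fixed part \cite{SZ}: the monodromy invariants of an admissible variation form a constant subvariation.

\begin{lemma}\label{basic}
a) One has $[\xi]=0$ if and only if $\omega_\xi=0$.

b) If $V$ has finite monodromy on a smooth variety $Y$, then so does $E$.

c) The set $Z_\xi$ is a closed complex analytic subset of $B(\C)$.
\end{lemma}

{\bf Proof}. a) If $\omega_\xi=0$, then $\nu_\xi$ is an invariant lift of $\xi$. Conversely, suppose that $\xi$ lifts to the fixed part of $E$. By strictness it lifts to $F^0$ of the fixed part, so $\nu_\xi$ is flat.

b) On a finite cover $V$ is constant. The monodromy of $E$ is then a morphism of mixed Hodge structures $H_1(Y)\to{\rm Hom}(\Gamma,V)$, see \cite{HZ}. Its source has weights $-1,-2$, and its target has weight $\leq-3$. So it is zero.

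c) Trivialize the local system $E$ near a point $t_0\in Z_\xi$. Along a differentiable arc in $Z_\xi$ the derivative of $\nu_\xi$ is real and lies in $F^{-1}V$. By (\ref{gap}) it vanishes. A real analytic set is locally connected by piecewise differentiable arcs. Thus near $t_0$ the set $Z_\xi$ is given by the holomorphic equation $\nu_\xi(t)=\nu_\xi(t_0)$. This proves the lemma.

\vskip 3mm
{\bf Remark}. Part c) is a variant of Beilinson's rigidity argument for regulators.

\section{Residues at the boundary}

\subsection{A good model}
Choose a model of $B$ over $\Z[1/6]$ carrying both sheaves $E_\ell$. Pass to a finite \'etale cover on which a lattice in $E_\ell$ is constant modulo $\ell^2$, and then apply Theorem 8.2 of \cite{dJ}. After this generically finite base change, $B$ is the generic fiber of $\overline{\mathcal B}-\mathcal D$, where:

\begin{itemize}
\item $\overline{\mathcal B}$ is regular, projective and flat over $\Z$, and $\mathcal D$ is a strict normal crossings divisor.
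\item The vertical part of $\mathcal D$ is the reduced locus $M=0$, for an integer $M$ divisible by $6$. All intersections of horizontal components of $\mathcal D$ are flat over $\Z$.
\item $E_\ell$ is lisse on $\overline{\mathcal B}-\mathcal D$, with monodromy congruent to $1$ modulo $\ell^2$.
\end{itemize}

We work with such a model in Sections 3, 4 and 5.1. Write $\overline B$ and $D$ for the generic fibers.

Let $x\in\overline{\mathcal B}$ have residue characteristic different from $\ell$, and let $J(x)$ be the set of components of $\mathcal D$ through $x$. The monodromy group of $E_\ell$ is pro-$\ell$. By Abhyankar's lemma, the inertia at $x$ acts through $\Z_\ell(1)^{J(x)}$. Its action is quasi-unipotent by Grothendieck's monodromy theorem, hence unipotent by the congruence. We get commuting logarithms $N_j:E_\ell\to V_\ell$, $j\in J(x)$, and the {\it residue map}
\begin{equation}\label{res}
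\rho_x:\Gamma\otimes\Q^{J(x)}\lra V_\ell\Big/\sum_{j\in J(x)}N_jV_\ell,\qquad \xi\otimes\mu\longmapsto\sum_j\mu_jN_j\widetilde\xi,
\end{equation}
where $\widetilde\xi$ is any lift of $\xi$. The operators at a generization $x'$ of $x$ are the $N_j$ with $j\in J(x')$. So ${\rm Ker}\,\rho_x$ depends only on the stratum of $x$. Here a stratum is a connected component of a locus where $J(x)$ is constant.

Let $S$ be a stratum of $\overline B$, with index set $J$. By (L), the same kernel is obtained from the Betti version of (\ref{res}) at any complex point of $S$. Fix a norm on the quotient of $\Gamma\otimes\R^J$ by the real span of this kernel, and denote by $\|\cdot\|_S$ the resulting seminorm on $\Gamma\otimes\R^J$. Fix also a norm on $\Gamma_\R$. For $y\in\R_{\geq0}^J$ put $|y|=\sum y_j$.

\subsection{Two local inequalities}
Below $z_j$ is a local equation of the $j$-th component of the boundary.

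\begin{lemma}\label{arch}
Let $x\in S(\C)$. There are a neighborhood $U$ of $x$ and a constant $C$ such that for all $\xi\in\Gamma_\R$ and $t\in Z_\xi\cap U$ one has
$$
\|\xi\otimes y\|_S\leq C\|\xi\|,\qquad y_j:=-\log|z_j(t)|.
$$
\end{lemma}

{\bf Proof}. Write $z_j=e^{2\pi i\tau_j}$. By admissibility, the Hodge filtration extends to Deligne's canonical extension of $E$, compatibly with the weight filtration \cite{Ks}. Hence in a flat frame
\begin{equation}\label{nilp}
\nu_\xi=\exp\Bigl(\sum\tau_jN_j\Bigr)a_\xi(z),
\end{equation}
where $a_\xi$ is holomorphic near $x$, linear in $\xi$, and lifts $\xi$. Modulo $\sum N_jV$ this equals $a_\xi(z)+\rho_x(\xi\otimes\tau)$. At a point of $Z_\xi$ its imaginary part is zero, so $\rho_x(\xi\otimes y)=-2\pi\,{\rm Im}\,a_\xi(z)$. This gives the bound.

\begin{lemma}\label{finite}
There is a constant $C$ with the following property. Let $t$ be a closed point of $B$, let $v$ be a finite place of $\Q(t)$, and let $x\in\overline{\mathcal B}$ be the reduction of $t$ at $v$. Let $J$ be the set of horizontal components through $x$, and $S$ the stratum of $\overline B$ with index set $J$ whose closure contains $x$. Then for $\xi\in K_t$
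$$
\|\xi\otimes y\|_S\leq C\|\xi\|\log|M|_v^{-1},\qquad y_j:=-\log|z_j(t)|_v,\quad j\in J.
$$
\end{lemma}

{\bf Proof}. Take $\ell\in\{2,3\}$ prime to $v$. Write $J(x)=J\sqcup J'$, and let $(\mu,\mu')$ be the vector of the valuations of the $z_j(t)$, $j\in J(x)$. The inertia group of $v$ maps to $\Z_\ell(1)^{J(x)}$ through this vector. It fixes a lift of $\xi$, and therefore
\begin{equation}\label{zero}
\rho_x(\xi\otimes\mu)=-\rho_x(\xi\otimes\mu').
\end{equation}

We claim that the kernel of $\rho_x$ on $\Gamma\otimes\Q^J$ is the kernel attached to $S$. Let $\phi$ be a Frobenius lift at $x$. Then $\phi N_j\phi^{-1}=cN_j$ for all $j\in J(x)$, with one scalar $c\neq0$. Up to an element of the inertia, which is normal and unipotent, a power of $\phi$ is a Frobenius lift at $v$. So by (F) the operator $\phi$ has no eigenvalue $1$ on $V_\ell$.

Put $W=V_\ell/\sum_{j\in J}N_jV_\ell$. Since $\phi$ is trivial on $\Gamma$, it acts by $c$ on the image of $\Gamma\otimes\Q^J$ in $W$. On $\sum_{j\in J'}N_jW$ its eigenvalues are $c\alpha$ with $\alpha\neq1$. Hence these two subspaces of $W$ meet in zero, as claimed.

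Thus $\|\cdot\|_S$ is bounded by a multiple of any norm on the realification of the finite dimensional $\Q$-space $(\Gamma\otimes\Q^{J(x)})/{\rm Ker}\,\rho_x$. Now (\ref{zero}) gives $\|\xi\otimes\mu\|_S\leq C\|\xi\||\mu'|$. The constant is uniform, because $\overline{\mathcal B}$ has finitely many strata. Finally, $\prod_{j\in J'}z_j$ divides $M$, so $|\mu'|\leq v(M)$. This proves the lemma.

\section{Auxiliary functions}

In this section we fix $\xi\in\Gamma_\R$, and drop it from the notation $\nu_\xi,r_\xi,\omega_\xi$. We also fix one component $B_\sigma$ of $B(\C)$. We say that $\xi$ is {\it nondegenerate} if the map $\omega:T_tB_\sigma\to F^{-1}V_t$ is injective at some point $t$.

\subsection{A plurisubharmonic function}
Let $r_j$ be the component of $r$ of type $(-1-j,-m+j)$, where $0\leq j\leq m-1$. Then $\overline{r_j}=r_{m-1-j}$. Choose a polarization $Q$ of $V$, and let $h$ be the Hodge metric. Put
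$$
c_j:=\binom{m-1}{j},\qquad g:=\sum_j c_j\|r_j\|^2,\qquad u:=(1+g)^{1/(m+1)}.
$$

\begin{proposition}\label{psh}
The smooth function $u$ is plurisubharmonic. It is strictly plurisubharmonic wherever $\omega$ is injective.
\end{proposition}

{\bf Proof}. Restrict to a disc with coordinate $z$. There is the standard decomposition
$$
\nabla_z=D_z+\theta,\qquad\nabla_{\bar z}=D_{\bar z}+\theta^*.
$$
The connection $D$ is real and metric, and preserves the Hodge types. The Higgs field $\theta$ raises $j$ by one and commutes with $D_{\bar z}$. The operator $\theta^*$ is both its adjoint and its complex conjugate.

Put $\alpha_j=D_zr_j$. The section $\nabla_zr=\omega(\partial_z)/2i$ is holomorphic, and has only the component $j=0$. Its conjugate $\nabla_{\bar z}r$ has only the component $j=m-1$. Therefore
$$
\alpha_0=\omega(\partial_z)/2i,\qquad D_{\bar z}\alpha_0=0,
$$
and for $1\leq j\leq m-1$
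$$
\alpha_j=-\theta r_{j-1},\qquad D_{\bar z}r_{j-1}=-\theta^*r_j,\qquad D_{\bar z}\alpha_j=\theta\theta^*r_j.
$$
Conjugation gives $\|\theta^*r_j\|=\|\alpha_{m-j}\|$ for $j\geq1$. Using $c_j=c_{m-1-j}$ and $c_j+c_{j-1}=\binom mj$, we find
$$
g_z=2\sum_jc_j\,h(\alpha_j,r_j),\qquad
g_{z\bar z}=2\sum_jc_j\bigl(\|\alpha_j\|^2+\|\theta^*r_j\|^2\bigr)=2\sum_j\binom mj\|\alpha_j\|^2.
$$
Since $c_j/\binom mj=(m-j)/m$, the Cauchy--Schwarz inequality yields
$$
|g_z|^2\leq2g_{z\bar z}\sum_j\frac{m-j}{m}\,c_j\|r_j\|^2=\frac{m+1}{m}\,g\,g_{z\bar z}.
$$
For the last equality we averaged the terms $j$ and $m-1-j$. With $s=1/(m+1)$ we get
$$
u_{z\bar z}=s(1+g)^{s-2}\Bigl((1+g)g_{z\bar z}-\frac{m}{m+1}|g_z|^2\Bigr)\geq s(1+g)^{s-2}g_{z\bar z}.
$$
As $g_{z\bar z}\geq2\|\alpha_0\|^2$, both assertions follow.

\subsection{Its growth}
Let $x$ be a complex point of a stratum $S$. Choose coordinates $(z_j)_{j\in J}$, $z'$ on a polydisc of radius $2$ centered at $x$, in which $D$ is $\prod z_j=0$. For $\mu\in\Z_{>0}^J$ consider the arcs
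\begin{equation}\label{arc}
q\longmapsto\bigl((\lambda_jq^{\mu_j})_{j\in J},\,z'\bigr),\qquad0<|q|\leq1,
\end{equation}
with parameters $1/2\leq|\lambda_j|\leq1$ and $|z'|\leq1$.

\begin{lemma}\label{growth}
There is a constant $C_0$, independent of $\mu$, such that on all arcs (\ref{arc})
$$
u\leq\psi_S(\mu)\log|q|^{-1}+C(\mu),\qquad
\psi_S(\mu):=C_0\Bigl(\|\xi\otimes\mu\|_S^2\,|\mu|^{m-1}\Bigr)^{1/(m+1)}.
$$
\end{lemma}

{\bf Proof}. The logarithm of the monodromy of an arc is $N=\sum\mu_jN_j$. There are at most $m$ Hodge types in $V$, so the monodromy theorem gives $N^m=0$ on $V$. This holds for every $\mu$. Hence any product of $m$ of the operators $N_j$ kills $V$, and the form $Q(N^{m-1}e,\bar e)$ depends only on the class of $e$ modulo $\sum N_jV$.

Fix an arc, and write $q=e^{2\pi i\tau}$, with $|{\rm Re}\,\tau|\leq1$ and $y={\rm Im}\,\tau\to\infty$. In this proof $C$ denotes constants independent of $\mu$, while the error terms may depend on the arc. We use two results from \cite{Sc}. First, a flat vector of $V$ has Hodge norm $O(y^{(m-1)/2})$. Second, period maps decrease distances, up to a factor depending only on the period domain. The latter gives $\|\cdot\|_\tau\leq C\|\cdot\|_{s\tau}$ for $1/2\leq s\leq1$.

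By (\ref{nilp}) we have $\nu=e^{\tau N}a(q)$, with $a$ holomorphic at $0$. Up to exponentially small terms, $\nu$ and its derivative agree with
$$
P(\tau)=e^{\tau N}a(0),\qquad P'(\tau)=e^{\tau N}e,\qquad e:=Na(0).
$$
The class of $e$ modulo $\sum N_jV$ is $\rho_x(\xi\otimes\mu)$. The derivative of $\nu$ is of a single Hodge type, so its norm is computed by $Q$. Hence
$$
\|P'(\tau)\|_\tau^2=|Q(e^{2iyN}e,\bar e)|+o(1)\leq C\|\xi\otimes\mu\|_S^2|\mu|^{m-1}y^{m-1}+o(y^{m-1}).
$$

The map $s\mapsto P'(s\tau)$ is a polynomial of degree $<m$. In any norm, its maximum on $[0,1]$ is at most a constant depending on $m$ times its maximum on $[1/2,1]$. So
$$
\|P(\tau)-P(0)\|_\tau\leq Cy\max_{1/2\leq s\leq1}\|P'(s\tau)\|_{s\tau}.
$$
Moreover ${\rm Im}\,P(0)$ is a flat vector of $V$. Altogether,
$$
\|r\|^2\leq C\|\xi\otimes\mu\|_S^2|\mu|^{m-1}y^{m+1}+o(y^{m+1}).
$$
Thus $\limsup_{q\to0}u/\log|q|^{-1}\leq\psi_S(\mu)$, for a suitable $C_0$. Since $u$ is subharmonic on the arc, the maximum principle gives
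$$
u\leq\psi_S(\mu)\log|q|^{-1}+\max_{|q|=1}u.
$$
The last term is bounded uniformly in the parameters of the arc. This proves the lemma.

\subsection{Regular functions with small poles}
Let us recall the monomial valuations $\ord_{S,\mu}$, $\mu\in\Z^J_{>0}$. Let $x\in\overline{\mathcal B}$ lie in the closure of $S$. Every nonzero $F\in\mathcal O_x[z_j^{-1}:j\in J]$ has an expansion
\begin{equation}\label{exp}
F=\sum_{a\in A}c_az^a,\qquad c_a\in\mathcal O_x,\quad c_a|_S\neq0,
\end{equation}
with $A\subset\Z^J$ finite. To get it, take the minimal generators of the smallest monomial fractional ideal containing $F$. Then $\ord_{S,\mu}F=\min_{a\in A}a\cdot\mu$, independently of $x$. For top degree forms we define $\ord_{S,\mu}$ by using a local generator of $\Omega^b_{\overline B}(D)$.

\begin{proposition}\label{functions}
Let $\xi$ be nondegenerate. Then there are regular functions $F_1,\ldots,F_e$ on $B$ and a constant $C_1$ such that the map $(F_1,\ldots,F_e)$ has finite fibers on a dense open subset of $B$, and
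\begin{equation}\label{star}
\ord_{S,\mu}F_i\geq|\mu|-C_1\|\xi\otimes\mu\|_S
\end{equation}
for all boundary strata $S$ and all $\mu\in\Z^J_{>0}$.
\end{proposition}

{\bf Proof}. Let $k$ be the field of constants of $B$. For a large integer $\kappa$, let $H_\kappa$ be the $k$-vector space of regular $b$-forms $\Phi$ on $B$ with
\begin{equation}\label{Hk}
\ord_{S,\mu}\Phi\geq-\kappa\psi_S(\mu)\quad\mbox{for all $S,\mu$}.
\end{equation}
Here $C_0$ is chosen so that Lemma \ref{growth} holds at one point of each component of each $S(\C)$. These conditions commute with extension of scalars. Since $\psi_S(\mu)\leq C_2|\mu|$ for an integer $C_2$, the space $H_\kappa$ consists of sections of $L_\kappa:=\Omega^b_{\overline B}((1+C_2\kappa)D)$.

\vskip 2mm
{\it Step 1: a holomorphic $b$-form on $B_\sigma$ with $\int|\Phi|^2e^{-2\kappa u}<\infty$ lies in $H_\kappa\otimes_k\C$.} Let $R_s$ be the set swept out by the points $q=e^{-s}$ of the arcs (\ref{arc}). By Lemma \ref{growth},
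$$
\int_{R_s}|\Phi|^2=O(e^{2\kappa\psi_S(\mu)s}).
$$
Suppose that $z^a$ occurs in the Laurent expansion of $\Phi$ in a logarithmic frame. Different monomials are orthogonal on $R_s$, so the integral is at least a positive multiple of $e^{-2s\,a\cdot\mu}$. Hence $a\cdot\mu\geq-\kappa\psi_S(\mu)$. In particular $\Phi$ is meromorphic along $D$, and therefore algebraic.

\vskip 2mm
{\it Step 2: $\dim H_\kappa\geq c\kappa^b$ for some $c>0$.} Choose a coordinate ball $|w|<1$ in $B_\sigma$, with center $p$, on which $u$ is strictly plurisubharmonic. Let $\chi\geq0$ be a cutoff function supported in it and equal to $1$ near $p$. For small $\gamma>0$ the function $\varphi=u+\gamma\chi\log|w|$ is plurisubharmonic on $B_\sigma-\{p\}$, and strictly so on the support of $\chi$.

The manifold $B_\sigma-\{p\}$ has a complete K\"ahler metric. On such a manifold, the H\"ormander--Demailly theorem (\cite{De}, Theorem 4.1) solves $\bar\partial\Psi=\beta$ with $\int|\Psi|^2e^{-2\kappa\varphi}<\infty$, for any $\bar\partial$-closed $(b,1)$-form $\beta$ with compact support on which $\varphi$ is strictly plurisubharmonic. Apply it to $\beta=\bar\partial(\chi P\,dw)$, where $P$ is a polynomial and $dw=dw_1\wedge\ldots\wedge dw_b$.

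Near $p$ the solution $\Psi$ is holomorphic, and vanishes to order $>\gamma\kappa-b$. Since $\varphi\leq u$, Step 1 applies to $\chi P\,dw-\Psi$. So all jets at $p$ of order $\leq\gamma\kappa-b$ are realized by $H_\kappa\otimes_k\C$.

\vskip 2mm
{\it Step 3: the functions.} Let $A=\{s_A=0\}$ be a smooth very ample divisor on $\overline B$ containing no stratum. We have $h^0(A,L_\kappa(-jA))=O(\kappa^{b-1})$, uniformly in $j\geq0$. So vanishing to order $\delta\kappa$ along $A$ imposes $O(\delta\kappa^b)$ linear conditions. Fix a small rational $\delta>0$. For all large and divisible $\kappa$ there is then a nonzero $\Phi\in H_\kappa$ divisible by $s_A^{\delta\kappa}$.

Choose a rational $\eta>0$ such that $\delta A-2\eta D$ is ample. Take $\kappa\geq1/\eta$ so large that
$$
\mathcal O(\delta\kappa A-2\eta\kappa D)\otimes\Omega^b_{\overline B}(D)^{-1}
$$
is very ample, and let $s_1,\ldots,s_e$ be a basis of its sections. Put $F_i=\Phi s_i/s_A^{\delta\kappa}$. These are regular functions on $B$, and their ratios give a projective embedding over $k$. Finally,
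$$
\ord_{S,\mu}F_i\geq2\eta\kappa|\mu|-\kappa\psi_S(\mu).
$$
Young's inequality gives $\psi_S(\mu)\leq\eta|\mu|+C_\eta\|\xi\otimes\mu\|_S$. This yields (\ref{star}), and proves the proposition.

\section{Proof of the main theorem}

\subsection{The nondegenerate case}

\begin{proposition}\label{runge}
Suppose that every nonzero element of $\Gamma_\R$ is nondegenerate. Then $K_t=0$ for all closed points of a dense open subset of $B$.
\end{proposition}

{\bf Proof}. Let $\xi_0\in\Gamma_\R$ be a unit vector. The unit sphere is compact. So it suffices to find a neighborhood $\Omega$ of $\xi_0$ in the sphere such that the set
$$
\Sigma:=\{t:\ \xi/\|\xi\|\in\Omega\ \mbox{for some nonzero}\ \xi\in K_t\}
$$
is not Zariski dense. Apply Proposition \ref{functions} to $\xi_0$. We will show that, for small $\Omega$, each function $F=F_i$ takes finitely many values on $\Sigma$. This is enough, since $(F_1,\ldots,F_e)$ has finite fibers on a dense open subset.

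Multiplying $F$ by an integer, we may assume that it has no vertical poles on $\overline{\mathcal B}$. By homogeneity and continuity, (\ref{star}) implies that every exponent $a$ in (\ref{exp}) satisfies $a\cdot y\geq|y|-C_1\|\xi_0\otimes y\|_S$ for all $y\in\R^J_{\geq0}$. Hence, if $\Omega$ is small,
\begin{equation}\label{key}
a\cdot y\geq\tfrac12|y|-C_1\|\xi\otimes y\|_S\qquad(\xi\in\Omega,\ y\in\R^J_{\geq0}).
\end{equation}

{\it Finite places}. Let $t\in\Sigma$. Use the expansion (\ref{exp}) at the reduction of $t$ at $v$. Lemma \ref{finite} and (\ref{key}) give $|F(t)|_v\leq|M|_v^{-CC_1}$. So there is a power $\Delta$ of $M$ such that $\Delta F(t)$ is an algebraic integer for all $t\in\Sigma$. The same $\Delta$ works after any shrinking of $\Omega$.

{\it Infinite places}. Cover $D(\C)$ by finitely many small neighborhoods as in Lemma \ref{arch}. There (\ref{key}) gives $|F|\leq Ce^{-|y|/2}$ on $Z_\xi$, uniformly in $\xi\in\Omega$. Thus, for each $\varepsilon>0$, the sets
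\begin{equation}\label{compact}
Z_\xi\cap\{|F|\geq\varepsilon\},\qquad\xi\in\Omega,
\end{equation}
lie in one compact subset of $B(\C)$.

By Lemma \ref{basic} c), the set $Z_{\xi_0}$ is complex analytic. On each of its irreducible components $|F|$ attains a maximum, so $F$ is constant there. Only finitely many components meet a given compact set. It follows that
$$
\Lambda:=\Delta F(Z_{\xi_0})\cup\{0\}
$$
is a countable compact subset of $\C$. Its logarithmic capacity is zero, so it has a compact neighborhood $\Lambda'$, stable under conjugation, of capacity $<1$. The section $r_\xi(t)$ is continuous in $(\xi,t)$. By the compactness of (\ref{compact}), we can therefore shrink $\Omega$ so that $\Delta F(Z_\xi)\subset\Lambda'$ for all $\xi\in\Omega$.

For $t\in\Sigma$, all conjugates of the algebraic integer $\Delta F(t)$ now lie in $\Lambda'$. By Fekete's theorem \cite{Fe}, a compact set of capacity $<1$ contains only finitely many complete sets of conjugate algebraic integers. This proves the proposition.

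\subsection{Degenerate directions}
We need the following consequence of the Ax--Schanuel theorem for variations of mixed Hodge structure, due to Chiu \cite{Ch} and Gao--Klingler \cite{GK}.

\vskip 2mm
{\it Consider an admissible graded-polarizable integral variation on a smooth connected variety $Y$. Let $H$ be the identity component of its algebraic monodromy group, and $\check{\mathcal D}$ the $H(\C)$-orbit of the Hodge filtration. Suppose that an irreducible analytic germ $L\subset Y$ is Zariski dense, and that a local lift of the period map sends it into an algebraic subvariety $Z\subset\check{\mathcal D}$. Then $\dim Y-\dim L\geq{\rm codim}\,Z$.}

\begin{proposition}\label{degenerate}
Suppose that some nonzero $\xi\in\Gamma_\R$ is degenerate. Then, after a dominant generically finite base change, there are a smooth morphism $\pi:B\to T$ whose fibers are geometrically connected curves, and a nonzero $\xi_1\in\Gamma$ whose class $[\xi_1]$ vanishes on the fibers of $\pi$.
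\end{proposition}

{\bf Proof}. Take a point $t\in B_\sigma$ which is generic over $\overline\Q$, and trivialize $E$ near $t$. Let $L$ be an irreducible component at $t$ of the fiber of $\nu_\xi$. It has positive dimension, since $\omega_\xi$ is nowhere injective. Let $Y$ be its Zariski closure. We show that $\omega_\xi$ vanishes on $Y$. For this we may replace $Y$ by a finite \'etale cover of its smooth locus, and assume that the algebraic monodromy group $H$ is connected.

Let $U\subset{\rm Hom}(\Gamma,V)$ be the kernel of the action of $H$ on $V$, and put $W=U(\R)\xi\subset V_\R$. By Andr\'e \cite{An}, $H$ is normal in the generic Mumford--Tate group. So $U$, and hence $W$, is a subvariation. The group $H/U$ is reductive, so $\xi$ has an invariant lift to $E_\R/W$. As in Lemma \ref{basic} a), the section $\nu_\xi$ is flat modulo $W_\C$. Thus $\omega_\xi|_Y$ takes values in $W_\C\cap F^{-1}V$. By (\ref{gap}),
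\begin{equation}\label{half}
\dim Y-\dim L\leq{\rm rank}\,(\omega_\xi|_Y)\leq\tfrac12\dim W.
\end{equation}

On the other hand, consider the map $\check{\mathcal D}\to E_\C$ which sends a filtration to the lift of $\xi$ in its $F^0$. It is $H(\C)$-equivariant, and its image is stable under translations by $W_\C$. So its fibers have codimension at least $\dim W$. The germ $L$ is mapped into one fiber. The Ax--Schanuel theorem gives $\dim Y-\dim L\geq\dim W$. Comparing with (\ref{half}), we get $W=0$, and so $\omega_\xi|_Y=0$.

Consequently there is a smooth connected curve $C\subset B_\sigma$, with $t$ in its closure, on which $[\xi]$ vanishes. The map $\Gamma\to H^1(C,V)$ is $\Q$-linear, so its kernel contains some $\xi_1\neq0$. Spread $C$ out to a family of curves $\mathcal C\to T$ of finite type over $\Q$. The map $\mathcal C\to B$ is dominant because $t$ is generic. After shrinking $T$, the family is topologically locally trivial, and $[\xi_1]$ vanishes on all fibers. Cutting $T$ by general hyperplanes makes $\mathcal C\to B$ generically finite and keeps it dominant. This proves the proposition.

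\subsection{The induction}
{\bf Proof of Theorem \ref{abstract}}. We use induction on $b$, and for fixed $b$ on $\dim\Gamma$. There is nothing to prove if $b=0$ or $\Gamma=0$.

\vskip 2mm
{\it Reduction to $\Gamma_0=0$}. Let $V^{\rm fix}$ be the subobject of geometric monodromy invariants. It is a direct summand of $V$. By Lemma \ref{basic} b), the component of any class $[\xi]$ in $V^{\rm fix}$ is zero. So dividing by $V^{\rm fix}$ does not change $\Gamma_0$, and we may assume $V^{\rm fix}=0$.

Now every $\xi\in\Gamma_0$ has a unique geometrically invariant lift in each realization. This lift is Galois invariant by uniqueness, and lies in $F^0$ by the theorem of the fixed part. Thus $\Gamma_0\subset K_t$ for all $t$, and we may replace $\Gamma$ by a complement of $\Gamma_0$.

\vskip 2mm
If all nonzero elements of $\Gamma_\R$ are nondegenerate, they remain so on a good model, and Proposition \ref{runge} applies. Otherwise take $\pi:B\to T$ and $\xi_1$ from Proposition \ref{degenerate}, with $\pi$ topologically locally trivial.

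\vskip 2mm
{\it The part of $V$ which comes from $T$}. The image $\Pi$ of the fundamental group of a geometric fiber of $\pi$ is a normal subgroup of the fundamental group of $B$. By semisimplicity there is a canonical decomposition $V=V^\pi\oplus V'$ into subobjects, where $V^\pi$ consists of the vectors with finite $\Pi$-orbit. Let $E^\pi=E/V'$, and let $K^\pi_t\supset K_t$ be its spaces of relations.

By Lemma \ref{basic} b), $E^\pi$ has finite monodromy on the fibers. So it becomes geometrically constant, in every realization, on a finite cover of a fiber. Therefore $K^\pi_t$ depends only on $\pi(t)$.

Choose a smooth connected locally closed $T'\subset B$ which is dominant and generically finite over $T$. Put
$$
\Gamma':={\rm Ker}\bigl(\Gamma\to H^1(T'(\C),V^\pi)\bigr).
$$
Since $\dim T'=b-1$, the inductive hypothesis gives $K^\pi_t\subset\Gamma'$ on a dense open subset of $T'$. Hence $K_t\subset\Gamma'$ on a dense open subset of $B$.

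\vskip 2mm
{\it The subspace $\Gamma'$ is proper}. Suppose that $\xi_1\in\Gamma'$. The monodromy group of $E^\pi$ on $T'$ has finite index in its monodromy group on $B$. So the $V^\pi$-component of $[\xi_1]$ vanishes on $B$. The $V'$-component vanishes on the fibers of $\pi$, and $V'$ has no $\Pi$-invariants. By the inflation--restriction sequence it vanishes on $B$ too. This contradicts $\Gamma_0=0$.

So $\dim\Gamma'<\dim\Gamma$. Applying the inductive hypothesis to the datum restricted to $\Gamma'$ completes the proof.

\begin{corollary}\label{constructible}
For every extension datum, $B$ is a finite union of locally closed subsets on each of which $K_t$ is constant. In particular, only finitely many subspaces of $\Gamma$ occur as spaces of relations.
\end{corollary}

{\bf Proof}. The geometric invariants of $E$ form an extension of $\Gamma_0$ by $V^{\rm fix}$, pulled back from the field of constants of $B$. Since $V^{\rm fix}$ is a direct summand of $V$, this extension computes $K_t\cap\Gamma_0$. So $K_t\cap\Gamma_0$ does not depend on $t$. By Theorem \ref{abstract}, $K_t$ is constant on a dense open subset. We conclude by noetherian induction.

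\subsection{Applications to cycles}
{\bf Proof of Theorem \ref{main}}. Spread out $f$ and a basis of $\Gamma$ over a finitely generated $\Q$-subalgebra of $\C$. We get a family over a smooth connected quasi-projective $\Q$-scheme $\mathfrak B$, from which the given one is pulled back by a dominant map $B\to\mathfrak B$. Let $\mathfrak B^\circ$ be the open subset which Theorem \ref{abstract} provides for the datum of Section 2.2, and let $B^\circ$ be its preimage.

Suppose that $\xi$ vanishes on $X_t$ with $t\in B^\circ(\C)$, and let $t_0\in\mathfrak B^\circ$ be the image of $t$. Extension of the base field is injective on rational higher Chow groups. So $\xi$ vanishes over $t_0$, and hence over a smooth dense open subset of its closure. This subset contains a closed point of $\mathfrak B^\circ$. Therefore $[\xi]=0$ on $\mathfrak B(\C)$, and so on $B$. By Lemma \ref{basic} a), the regulator $r_\xi$ is flat. It vanishes at $t$, so it vanishes everywhere.

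\vskip 3mm
{\bf Proof of Corollary \ref{cor2}}. Apply Theorem \ref{main}, with $n=m=k+1$, to the $k$-th power of the universal elliptic curve over $Y_1(N)$. The base is an affine curve, so $[\xi]=0$ means that the Betti class of $\xi$ is zero. In that case the residues of $\xi$ at all cusps vanish.

For each $j\in\Z/N\Z$ there is a cusp where the residue of ${\rm Eis}^k(aP)$ is the value $B_{k+2}(\{aj/N\})$ of the Bernoulli polynomial, times a nonzero factor independent of $a$ (\cite{Be}, \cite{SS}). These functions of $j$, for $0<a<N/2$, are linearly independent, since the Bernoulli determinant $D_{k+2,N}$ is nonzero \cite{Br}. So every nontrivial combination $\xi$ of the symbols has $[\xi]\neq0$, and the corollary follows.

\subsection{Generalizations}
The hypothesis that $n\leq m$ or $n>d$ gave us both $F^0V=0$ and condition (F). Without it, a lift of $\xi$ to $F^0$, or a Frobenius invariant lift at a bad prime, need not be unique, and the proofs of Section 3 break down. The first case which we do not cover is $CH^3(\mathcal X,2)$ for a family of threefolds.

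\begin{problem}
Prove Theorem \ref{main} for $2\leq m<n\leq d$.
\end{problem}

\end{document}
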